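\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pd}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Inelastic collisions of solitary waves of arbitrary size in the FPU lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show, without any smallness assumption, that elastic collisions single out
the Toda lattice among the Fermi Pasta Ulam lattices. Suppose that the Taylor
series of the potential is not that of a Toda or harmonic potential. Then a
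linearly stable solitary wave of any amplitude overtakes slower stable waves
inelastically, except for at most finitely many speeds of the slower wave. The
same holds for head-on collisions if its speed is at least $\sinh1\approx1.18$
times the sound speed. For almost all speeds, the co-propagating $N$-soliton
states, constructed for small waves by Mizumachi \cite{Mi3}, are not pure
multi-solitons.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about collisions of solitary waves in the FPU lattice
$$\ddot q(t,n)=V'(q(t,n+1)-q(t,n))-V'(q(t,n)-q(t,n-1)),\qquad (t,n)\in\R\times\Z.$$
In terms of $r(t,n)=q(t,n+1)-q(t,n)$, $p=\dot q$ and $u={}^t(r,p)$, the equation reads
\begin{equation}\label{eq:FPU}
\frac{du}{dt}=JH'(u),\qquad
J=\begin{pmatrix}0&e^\pd-1\\1-e^{-\pd}&0\end{pmatrix},\qquad
H(u)=\sum_{n\in\Z}\Bigl(\frac{p^2}2+V(r)\Bigr),
\end{equation}
where $(e^{\pm\pd}f)(n)=f(n\pm1)$. Solitary waves $u_c(n-ct-\gamma)$, with
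$u_c={}^t(r_c,p_c)$, exist for a large class of potentials by Friesecke and Wattis \cite{FW}.
Their stability was proved by Friesecke and Pego \cite{FP1,FP2,FP3,FP4} at low
energy, by Mizumachi and Pego \cite{MP} for the Toda lattice, and by Herrmann and
Matthies \cite{HM} at high energy for potentials of Lennard-Jones type.

In the Toda lattice, solitary waves leave a collision with nothing changed but
their phases \cite{Hi,To}. For other potentials, Hoffman and Wayne \cite{HW1,HW2}
constructed counter-propagating two-soliton states of small amplitude and
bounded the energy lost in the collision from above. Mizumachi \cite{Mi2,Mi3}
proved that $N$ small co-propagating waves are stable, and that exactly one
solution converges to their sum in one direction of time. These results do not
say whether that solution is again a sum of solitary waves in the other direction
of time. Formal normal form computations \cite{HK,GPR} suggest that it is not,
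but we know of no published proof for any FPU lattice.

For the quartic KdV equation, inelasticity was proved by Martel and Merle when one
soliton is much smaller than the other \cite{MM1}, when the two are nearly equal
\cite{MM2}, and for an explicit range of speeds \cite{MM3}. Mu\~noz \cite{Mu}
treated general nonlinearities when both solitons are small and one is much smaller
than the other. We deal with general potentials and use no small parameter.

We assume
\begin{equation}\tag{H1}
V\in C^\infty(\R;\R),\quad V(0)=V'(0)=0,\quad V''(0)=1,\quad V'''(0)\in\{0,1\}.
\end{equation}
The last two conditions are normalizations. Put $F(r)=V'(r)-r$. Let
$F_T(r)=e^r-1-r$ if $V'''(0)=1$, and let $F_T=0$ if $V'''(0)=0$. Our second
assumption is that for some integer $m\ge3$ and some $a\ne0$,
\begin{equation}\tag{H2}
F(r)-F_T(r)=ar^m+O(r^{m+1})\quad\text{as $r\to0$}.
\end{equation}
Every analytic potential other than the Toda and harmonic ones satisfies (H2).
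We call a solitary wave \emph{stable} if it has the properties (P1)--(P3) listed
below. The essential one is the linear stability condition of Friesecke and Pego.
The wave $u_{-c}={}^t(r_c,-p_c)$ moves to the left, and is called stable if $u_c$ is.
A solution $u$ is an \emph{$N$-soliton state} with speeds $c_1,\dots,c_N$ if
\begin{equation}\label{eq:state}
\lim_{t\to-\infty}\Bigl\|u(t)-\sum_{j=1}^Nu_{c_j}(\cdot-c_jt-\gamma_j)\Bigr\|_{l^2}=0
\end{equation}
for some $\gamma_j\in\R$. Our main result is the following.

\begin{theorem}\label{thm:1}
Assume {\rm(H1)} and {\rm(H2)}, and let $u_c$ be a stable wave with $c>1$. There is a
finite set $\mathcal E\subset(1,c)$ such that the following holds for every stable wave
$u_{c'}$ with $c'\in(1,c)\setminus\mathcal E$ and every solution $u$ of
\eqref{eq:FPU} which is bounded in $l^2$ on $\R$.
\begin{itemize}
\item[(i)] If $u$ is a $2$-soliton state formed by $u_c$ and $u_{c'}$, with any phases, then
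\begin{equation}\label{eq:loss}
\limsup_{t\to+\infty}\|u(t)\|_{l^2(n\le\sigma t)}>0\quad\text{for every $\sigma>1$}.
\end{equation}
In particular, $u$ does not converge as $t\to+\infty$ to any finite sum of
supersonic solitary waves moving to the right.
\item[(ii)] Let $c\ge\sinh1$. If $u$ is a $2$-soliton state formed by $u_c$ and $u_{-c'}$, with any phases,
then there are no $\gamma_+,\gamma_+'\in\R$ such that
$$\lim_{t\to+\infty}\|u(t)-u_c(\cdot-ct-\gamma_+)-u_{-c'}(\cdot+c't-\gamma_+')\|_{l^2}=0.$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:2}
Assume {\rm(H1)} and {\rm(H2)}. Let $c\mapsto u_c$ be a curve of stable waves as in
{\rm(P1)}, defined on an open set $\mathcal I\subset(1,\infty)$, and let $N\ge2$. For
Lebesgue almost all $c_1<\dots<c_N$ in $\mathcal I$ and for all phases, a bounded
solution satisfying \eqref{eq:state} satisfies \eqref{eq:loss}.
\end{theorem}

\begin{corollary}\label{cor}
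Let $V$ be real analytic and satisfy {\rm(H1)}. If one stable wave overtakes stable
waves of infinitely many different speeds elastically, then $V(r)=e^r-1-r$.
\end{corollary}

The corollary follows from Theorem \ref{thm:1}(i), because the harmonic lattice has
no stable wave.

\begin{remark}
Stability is known in the following cases, so the theorems are unconditional there
(see Appendix \ref{sec:app}):
\begin{itemize}
\item small waves when $V'''(0)\ne0$, which is the setting of \cite{Mi3};
\item high-energy waves of the Lennard-Jones chain, colliding with each other or with small waves;
\item waves in any compact range of supersonic speeds, for potentials close to the Toda potential.
\end{itemize}
A potential that is smooth only on an interval is covered as long as the values of
$r$ stay in a compact subinterval, as they do in an elastic collision.
We do not show that $\mathcal E$ is empty, we give no lower bound in
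\eqref{eq:loss}, and we do not treat head-on collisions with $c<\sinh1$.
\end{remark}

Like Martel and Merle \cite{MM3}, we find the obstruction in the far tail of the
solution. Long before the collision, the tail of the slower wave is scattered by the
faster one. The scattered part has an exponential tail which an elastic collision
cannot have. Its amplitude is a value of a meromorphic function $R$ that depends only
on the faster wave. The main point is that $R\not\equiv0$, although nothing is known
about the shape of that wave. We show that $R\equiv0$ would force a second scattering
coefficient to vanish identically. That coefficient has a pole whose residue depends
only on the constant $a$ in (H2) and on the tail of the wave. The idea that a resonance
with a nonzero coefficient obstructs integrability goes back to Zakharov and Schulman \cite{ZS}.

The paper is organized as follows. We define $R$ in Section \ref{sec:scat} and
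prove $R\not\equiv0$ in Section \ref{sec:pole}. Section \ref{sec:states} contains
weighted estimates for $N$-soliton states. Overtaking collisions are treated in Section
\ref{sec:over} and head-on collisions in Section \ref{sec:head}.

Put $\lambda(z)=2\sinh(z/2)$. For $|c|>1$, let $\kappa=\kappa(c)$ be the positive root of
$\lambda(\kappa)=|c|\kappa$. A wave $u_c$ with $c>1$ is stable if it has the following properties.
\begin{itemize}
\item[(P1)] It lies on a curve $c\mapsto u_c$ of solitary waves with even $r_c$, and this curve is $C^1$
with values in $H^2(\R;e^{2\alpha|x|}dx)$ for some $\alpha>0$.
\item[(P2)] $r_c(x)=Ae^{-\kappa|x|}+O(e^{-(\kappa+\eta)|x|})$ for some $A\ne0$ and $\eta>0$.
\item[(P3)] Let $\mathcal U(t,s)$ be the propagator of $\dot v=JH''(u_c(\cdot-ct))v$, and let
$M=e^\pd\mathcal U(1/c,0)$. For some $\alpha\in(0,\kappa)$, the spectrum of $M$ on
$l^2_\alpha=\{v:e^{\alpha n}v\in l^2\}$ lies in the open unit disc, except for the eigenvalue $1$.
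This eigenvalue has algebraic multiplicity two, and its generalized eigenspace is spanned by $\pd_xu_c$ and $\pd_cu_c$.
\end{itemize}
By Claim \ref{cl:weight}, (P3) then holds for every $\alpha\in(0,\kappa)$.

We end with some notation. We write $\|\cdot\|$ for the $l^2$ norm,
$\Delta=e^\pd-2+e^{-\pd}$, and $\hat\varphi(z)=\int_\R e^{-zx}\varphi(x)dx$. Thus
$\ddot r=\Delta(r+F(r))$ and $\Delta e^{zx}=\lambda(z)^2e^{zx}$. The space $E_\theta$ consists of
the continuous functions $w$ on $\R$ with $\sup e^{-\theta x}|w(x)|<\infty$. For a function $g$ on
$(-\infty,t_0]\times\Z$, let
$$\|g\|_{X_{k,\ell}}=\sup_{t\le t_0}\|e^{-kn-\ell t}g(t)\|.$$
The time $t_0$ is taken as negative as necessary. The letter $\eta$ denotes a positive
constant which may decrease from line to line. Since $J$ is bounded on each $l^2_\alpha$,
the weighted norms of solutions that we use stay finite on bounded time intervals once they
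are finite at one time. Finally, \eqref{eq:FPU} is invariant under $t\to-t$ and under
$n\to-n$ in $r$, with the corresponding changes of $p$.

\section{Scattering by a solitary wave}\label{sec:scat}
In this section and the next, $u_c$ is a stable wave with $c>1$. We write $x=n-ct-\gamma$ and
$b=F'(r_c)$. The function $b$ is even and $|b|\lesssim e^{-\kappa|x|}$.

Let $\nu(z)=cz-\lambda(z)$. On $[0,\kappa]$ this function is concave, vanishes at both ends, and
attains its maximum $\nu_0$ at a point $s_0$. For $\re\mu>-\nu_0$, the set
$$I(\mu)=\{\theta\in\R: c\theta+\lambda(|\theta|)<\re\mu\}$$
is a nonempty open interval. It contains $[-\kappa,0]$ if $\re\mu>0$. For real $\mu>-\nu_0$,
define the real numbers $k=k(\mu)$ and $z_1=z_1(\mu)$ by
$$ck+\lambda(k)=\mu,\qquad \nu(z_1)=\mu,\quad z_1<-s_0.$$
Both extend analytically to complex $\mu$ near this half line. The left end of $I(\mu)$ is $z_1$, and
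$I(\mu)=(z_1,k)$ for $\mu>0$.

The symbol of $J$ on $e^{zn}$ is conjugate to
$\lambda(z)\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and
$|\re\lambda(z)|\le\lambda(|\re z|)$. Hence
\begin{equation}\label{eq:free}
\|e^{-\theta n}e^{tJ}v\|\lesssim e^{\lambda(|\theta|)|t|}\|e^{-\theta n}v\|\qquad(\theta,t\in\R).
\end{equation}
Let $Gg$ be the first component of $\int_{-\infty}^te^{(t-s)J}J\,{}^t(g(s),0)\,ds$. It is the retarded
solution of $\ddot\rho=\Delta(\rho+g)$. By \eqref{eq:free}, $G$ is bounded on $X_{\theta,\ell}$ if
$\ell>\lambda(|\theta|)$.

\begin{lemma}\label{lem:one}
Suppose $\ell>\lambda(|\theta|)$ and $\ell+c\theta>0$. Then $1-bG$ is invertible on $X_{\theta,\ell}$,
uniformly in $t_0$. The inverses agree on the intersection of any two such spaces.
\end{lemma}
\begin{proof}
Put $\mu=\ell+c\theta$ and $Y_{\theta'}=X_{\theta',\mu-c\theta'}$. The weight of $Y_{\theta'}$ is a
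constant times $e^{-\theta'x-\mu t}$. The operator $G$ is bounded on $Y_{\theta'}$ for $\theta'\in I(\mu)$, and
$b$ maps $Y_{\theta'}$ to $Y_{\theta''}$ if $|\theta'-\theta''|\le\kappa$.

Fix $\alpha\in(0,\kappa)$. By (P3), solutions of the linearized equation grow at most linearly in the
weight $e^{\alpha x}$. So the retarded Green operator $G_b$ of that equation is bounded on
$Y_{-\alpha}$, and $1+bG_b$ inverts $1-bG$ there. Both $\theta$ and $-\alpha$ lie in $I(\mu)$. Hence for large $l$, the operator
$(bG)^l$ maps $Y_\theta$ to $Y_{-\alpha}$ and $Y_{-\alpha}$ to $Y_\theta$. The inverse on $Y_\theta$ is
$\sum_{i<2l}(bG)^i+(bG)^l(1+bG_b)(bG)^l$.
\end{proof}

Next we consider solutions of the linearized equation whose first component is $e^{\mu t}w(x)$, that is,
\begin{equation}\label{eq:lin}
(\mu-c\pd_x)^2w=\Delta((1+b)w).
\end{equation}
Put $D_\mu(z)=(\mu-cz)^2-\lambda(z)^2$ and
$$m_\mu(z)=\frac{\lambda(z)^2}{D_\mu(z)}
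=\frac{\lambda(z)}2\Bigl(\frac1{\mu-cz-\lambda(z)}-\frac1{\mu-\nu(z)}\Bigr).$$
In a vertical strip, $D_\mu$ has finitely many zeros and $1/D_\mu=O(|z|^{-2})$ at infinity. The inequality
$|\re\lambda(z)|\le\lambda(|\re z|)$, together with its equality case, gives the following facts.
\begin{itemize}
\item $D_\mu$ has no zero with $\re z\in I(\mu)$.
\item For $\mu>0$, the only zero on the line $\re z=k$ is the simple zero $k$.
\item The zeros of $D_0$ in $|\re z|\le\kappa$ are $0$ (double) and $\pm\kappa$ (simple). So for small $\mu$, the function $D_\mu$ has exactly
four zeros in a slightly larger strip. They are $k$ and the roots $z_1,z_2,z_3$ of $\nu(z)=\mu$ near $-\kappa,0,\kappa$.
For small $\mu>0$ we have $0<k<z_2<z_3<\kappa$ and $z_1(-\mu)=-z_3(\mu)$.
\end{itemize}
Let $K_\mu$ be convolution with the continuous function
$$K_\mu(x)=\frac1{2\pi i}\int_{\re z=\theta}e^{zx}m_\mu(z)\,dz,\qquad\theta\in I(\mu).$$
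This kernel does not depend on $\theta$, so $K_\mu$ is bounded on $E_\theta$ for all $\theta\in I(\mu)$. For $\re\mu>0$ and
exponentially decaying $\varphi$, we have $G(e^{\mu t}\varphi(x))=e^{\mu t}(K_\mu\varphi)(x)$.

Move the contour to the right, to a line $\re z=\theta'$ free of zeros. If only simple poles are crossed and $e^{-\theta'x}\varphi\in L^1$, then
\begin{equation}\label{eq:shift}
K_\mu\varphi=\sum_{z\ \rm crossed}\vartheta_z\hat\varphi(z)e^{zx}+O(e^{\theta'x})\quad\text{on $\R$},
\qquad\vartheta_z=-\operatorname{Res}_zm_\mu .
\end{equation}
In particular,
\begin{equation}\label{eq:res}
\vartheta_k=\frac{\lambda(k)}{2(c+\cosh\frac k2)},\qquad
\vartheta_{z_2}=-\frac{\lambda(z_2)}{2(c-\cosh\frac{z_2}2)}.
\end{equation}

\begin{lemma}\label{lem:fred}
On $E_\theta$ with $\theta\in I(\mu)$, the operator $1-K_\mu b$ has an inverse which is meromorphic in $\mu$ and
holomorphic for $\re\mu>0$. The inverses for different $\theta$ agree.
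\end{lemma}
\begin{proof}
The operator $K_\mu b$ is holomorphic in $\mu$, and it is compact by the Arzel\`a--Ascoli theorem. It maps $E_\theta$
to $E_{\theta'}$ when $\theta'\in I(\mu)$ and $|\theta-\theta'|\le\kappa$. Hence a solution of $w=\psi+K_\mu(bw)$ in one of
these spaces lies in every other one that contains $\psi$.

Suppose $\psi=0$ and $\re\mu>0$. Then $g=e^{\mu t}(bw)(x)$ lies in $X_{0,\re\mu}$ and solves $g=bGg$. So $w=0$ by Lemma
\ref{lem:one}. The analytic Fredholm theorem completes the proof.
\end{proof}

For $\mu$ near $[0,\infty)$, we define $w_\mu$ and $\varphi_\mu$ by
\begin{equation}\label{eq:w}
w_\mu=e^{kx}+K_\mu\varphi_\mu,\qquad\varphi_\mu=bw_\mu,\qquad w_\mu-e^{kx}\in E_\theta,
\end{equation}
where $\theta\in I(\mu)$ and $|\theta-\re k|<\kappa$. Then $w_\mu$ solves \eqref{eq:lin}, and
$w_\mu=O(e^{kx})$ for $\mu>0$ by \eqref{eq:shift}. The \emph{transmission} and \emph{reflection coefficients} are
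\begin{equation}\label{eq:TR}
T(\mu)=1+\vartheta_k\hat\varphi_\mu(k),\qquad R(s)=\hat\varphi_{\nu(s)}(s).
\end{equation}

\begin{lemma}\label{lem:mero}
{\rm(i)} $R$ is holomorphic near every $s\in\C$ with $\nu(s)>0$ and $|\re s-k(\nu(s))|<\kappa$. It is meromorphic near $[0,\kappa]$.

{\rm(ii)} $T$ is holomorphic near $(0,\infty)$ and meromorphic near $0$, and $T\not\equiv0$.
\end{lemma}
\begin{proof}
We have $|\varphi_\mu|\lesssim e^{-\kappa|x|}(|e^{kx}|+e^{\theta x})$. Near $\mu>0$ we take $\theta$ close to $k$, and near
$\mu=0$ we take $\theta=-\kappa/4$. This proves the claims on holomorphy and meromorphy, except for $R$ near $s=\kappa$.

For $\mu$ near $0$, \eqref{eq:shift} gives
$$w_\mu=Te^{kx}+\vartheta_{z_2}\hat\varphi_\mu(z_2)e^{z_2x}+w^\flat_\mu,$$
where $w^\flat_\mu\in E_{\kappa/2}$ is meromorphic in $\mu$. By (P2), $b_-(z)=\int_{-\infty}^0e^{-zx}b\,dx$ extends
meromorphically to a neighborhood of $\kappa$. With $\mu=\nu(s)$,
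$$R(s)=\int_0^\infty e^{-sx}\varphi_\mu\,dx+\int_{-\infty}^0e^{-sx}bw_\mu^\flat\,dx
+Tb_-(s-k)+\vartheta_{z_2}\hat\varphi_\mu(z_2)b_-(s-z_2).$$
The functions $s-k$ and $s-z_2$ have positive derivatives at $s=\kappa$. So $R$ is meromorphic there.

To see that $T\not\equiv0$, let $\mu\ne0$ be small and purely imaginary. Then $k$ and $z_2$ are imaginary, and
\eqref{eq:res} gives $\vartheta_k=i\theta_1$ and $\vartheta_{z_2}=-i\theta_2$ with $\theta_1\theta_2>0$. Since
$\overline{m_\mu(z)}=m_\mu(-\bar z)$, we have
$$K_\mu(x)-\overline{K_\mu(-x)}=\vartheta_ke^{kx}+\vartheta_{z_2}e^{z_2x}.$$
The integral $\int\overline{\varphi_\mu}w_\mu=\int b|w_\mu|^2$ is real. Inserting \eqref{eq:w} and taking imaginary parts, we get
$2\im\hat\varphi_\mu(k)=\theta_1|\hat\varphi_\mu(k)|^2-\theta_2|\hat\varphi_\mu(z_2)|^2$. Therefore
$|T|^2=1+\theta_1\theta_2|\hat\varphi_\mu(z_2)|^2\ge1$.
\end{proof}

We will also use a reciprocity formula. Let $\mu>0$, and let $\varphi-bK_\mu\varphi=\psi$, where $\varphi$ is bounded and
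$e^{-kx}\varphi\in L^1$. Multiply by $w_\mu(-x)$ and integrate. Using \eqref{eq:w}, the evenness of $b$ and the bound
$K_\mu(x)=O(e^{kx})$, we obtain
\begin{equation}\label{eq:recip}
\hat\varphi(k)=\int_\R\psi(x)w_\mu(-x)\,dx .
\end{equation}
For $\psi=be^{sx}$ with $\nu(s)=\mu$, the right side is $R(s)$. For $\psi=be^{-kx}\cdot e^{2kx}=be^{kx}$, it is $\hat\varphi_\mu(k)$.

\section{Nonvanishing of the reflection coefficient}\label{sec:pole}
This is the only section in which (H2) is used directly.

\begin{proposition}\label{prop:R}
Under {\rm(H1)} and {\rm(H2)}, the reflection coefficient of a stable wave does not vanish identically.
\end{proposition}

We first match the tail of $r_c$ with an exact solution of the Toda lattice. The tail may contain
oscillating modes, so we need complex parameters.

\begin{lemma}\label{lem:match}
There are functions $\tilde b(x)$ and $\Phi_\omega(x)$, defined and smooth for large $x$, with the following
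properties. The function $\Phi_\omega$ is holomorphic in $\omega$ near $(-\nu_0,\infty)$. With $k=k(\omega)$, and locally uniformly in $\omega$,
\begin{gather}
(\omega-c\pd_x)^2\Phi_\omega=(1+\tilde b)\Delta\Phi_\omega,\qquad
\Delta\Phi_\omega=\lambda(k)^2e^{kx}+O(|e^{(k-\kappa)x}|),\label{eq:Phi}\\
b-\tilde b=amA^{m-1}e^{-(m-1)\kappa x}+O(e^{-((m-1)\kappa+\eta)x}).\label{eq:bb}
\end{gather}
\end{lemma}
\begin{proof}
If $V'''(0)=0$, take $\tilde b=0$ and $\Phi_\omega=e^{kx}$. Now let $V'''(0)=1$.

We recall Hirota's formula \cite{Hi,To}. Let $\zeta_i$ be finitely many nonzero numbers with $\zeta_i\zeta_l\ne1$ for $i\ne l$. Put
$$e_i=d_i\zeta_i^{2n}e^{-(\zeta_i-1/\zeta_i)t},\qquad
A_{il}=\Bigl(\frac{\zeta_i-\zeta_l}{1-\zeta_i\zeta_l}\Bigr)^2,\qquad
\tau=\sum_{\mathcal S}\prod_{i\in\mathcal S}e_i\prod_{i<l\in\mathcal S}A_{il},$$
where $\mathcal S$ runs over all subsets of the indices. Then $\pd_t^2\log\tau=e^{\Delta\log\tau}-1$. After clearing
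denominators this is an algebraic identity, so it holds for complex $\zeta_i$ and $d_i$.

Let $y_1,\dots,y_L$ be the zeros of $D_0$ with $-m\kappa<\re y_i\le-\kappa$. They are simple. Indeed, a multiple zero
$y\ne0$ would satisfy $cy=\pm\lambda(y)$ and $c=\pm\cosh(y/2)$. Then $c^2y^2=4(c^2-1)$, so $y$ would be real and equal to $\pm\kappa$, where the zeros are simple.

Choose $\zeta_i=\pm e^{y_i/2}$ so that $cy_i=\zeta_i-1/\zeta_i$. Then $|\zeta_i|<1$, and $e_i=d_ie^{y_ix}$ with $x=n-ct$.
So $\tau$ is a function of $x$ which tends to $1$ as $x\to\infty$. For large $x$, the function $\tilde r=\Delta\log\tau$ solves
$c^2\tilde r''=\Delta(\tilde r+F_T(\tilde r))$.

We choose the $d_i$ in finitely many steps, starting from $d_i=0$. Suppose that $r_c-\tilde r=O(e^{-\theta x})$ as $x\to\infty$, where
$\kappa\le\theta<m\kappa$. By (H2),
$$(c^2\pd_x^2-\Delta)(r_c-\tilde r)=\Delta\bigl(F(r_c)-F_T(\tilde r)\bigr),\qquad
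F(r_c)-F_T(\tilde r)=O(e^{-\min(\theta+\kappa,m\kappa)x}).$$
Cut off to large $x$, take the Laplace transform, and move the contour to the left. For any
$\theta'\in(\theta,\min(\theta+\kappa,m\kappa))$ such that $\re z=-\theta'$ is free of zeros, we get
$$r_c-\tilde r=\sum_{-\theta'<\re y_i\le-\theta}\delta_ie^{y_ix}+O(e^{-\theta'x}).$$
Replace $d_i$ by $d_i+\delta_i/\lambda(y_i)^2$. This changes $\tilde r$ by $\sum\delta_ie^{y_ix}+O(e^{-(\theta+\kappa)x})$, so that now
$r_c-\tilde r=O(e^{-\theta'x})$. After finitely many steps we reach $\theta>(m-1)\kappa$. Put $\tilde b=e^{\tilde r}-1$. Then
$b-\tilde b=(F-F_T)'(r_c)+O(e^{-\theta x})$, and \eqref{eq:bb} follows from (H2) and (P2).

Finally, add one more index $0$ with $\zeta_0=-e^{k/2}$, so that $e_0=d_0e^{\omega t+kx}$. None of $\zeta_1,\dots,\zeta_L$ is a negative real number.
Indeed, if $\zeta_i$ is real then so is $y_i$, which forces $y_i=-\kappa$ and $\zeta_i=e^{-\kappa/2}$. Hence the $A_{0i}$ are
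holomorphic near real $\omega$. The derivative of $\log\tau$ with respect to $d_0$ at $d_0=0$ is $e^{\omega t}\Phi_\omega(x)$, where
$\Phi_\omega=e^{kx}\tau^\sharp/\tau$ and $\tau^\sharp$ is $\tau$ with $d_i$ replaced by $A_{0i}d_i$. Differentiating the equation for
$\log\tau$ gives the first part of \eqref{eq:Phi}. The second part follows from $\tau^\sharp/\tau=1+O(e^{-\kappa x})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:R}]
Let $\chi$ be a smooth function which equals $1$ near $+\infty$ and is supported in a half line on which Lemma \ref{lem:match} applies. Put
$$S_\omega=(1+b)\Delta(\chi\Phi_\omega)-(\omega-c\pd_x)^2(\chi\Phi_\omega).$$
This function vanishes near $-\infty$ and equals $(b-\tilde b)\Delta\Phi_\omega$ near $+\infty$. So, as $x\to\infty$,
\begin{equation}\label{eq:S}
S_\omega=e^{(k-(m-1)\kappa)x}\bigl(amA^{m-1}\lambda(k)^2+O(e^{-\eta x})\bigr).
\end{equation}
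As $\omega$ increases from $0$ to $\infty$, the difference $k(\omega)-z_1(\omega)$ increases from $\kappa$ to $\infty$. Since $m\ge3$, there is a unique
$\omega_*>0$ at which
$$k-z_1=(m-1)\kappa .$$
For $-\nu_0<\omega\le\omega_*$, we have $S_\omega\in E_\theta$ for all $\theta\in I(\omega)$. Let
$h_\omega=(1-K_\omega b)^{-1}K_\omega S_\omega$, and for $\omega<\omega_*$ put
$$\Theta(\omega)=\int_\R e^{-z_1x}(bh_\omega+S_\omega)\,dx .$$
Apply Lemma \ref{lem:fred} with $\theta$ slightly larger than $z_1$. It shows that $\int e^{-z_1x}bh_\omega$ is meromorphic near
$(-\nu_0,\omega_*]$ and holomorphic at $\omega_*$. Hence $\Theta$ is meromorphic near $(-\nu_0,\omega_*)$. By \eqref{eq:S},
\begin{equation}\label{eq:pole}
\Theta(\omega)=\frac{amA^{m-1}\lambda(k)^2}{(m-1)\kappa+z_1-k}+O(1)\qquad\text{as }\omega\uparrow\omega_* .
\end{equation}
Thus $\Theta\not\equiv0$.

Now suppose that $R\equiv0$. Let $\mu>0$ be so small that $T(\mu)\neq0$ and $1-K_{-\mu}b$ is invertible. Then
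$\hat\varphi_\mu(z_2)=\hat\varphi_\mu(z_3)=0$. Since $|\varphi_\mu|\lesssim e^{k(\mu)x-\kappa|x|}$, we may use \eqref{eq:shift} with
$\theta'=\kappa$. This gives
$$w_\mu=T(\mu)e^{k(\mu)x}+O(e^{\kappa x}).$$
Put $\omega=-\mu$ and $k=k(\omega)=-k(\mu)$. Since $b$ is even, $w_\mu(-x)$ solves \eqref{eq:lin} with $\omega$ in place of $\mu$. Therefore
$$h(x)=T(\mu)^{-1}\lambda(k)^2w_\mu(-x)-\Delta(\chi\Phi_\omega)(x)$$
satisfies
$$(\omega-c\pd_x)^2h-\Delta h=\Delta(bh+S_\omega).$$
By \eqref{eq:Phi}, $h=O(e^{-\kappa x})$ as $x\to+\infty$. Also $h=O(e^{kx})$ as $x\to-\infty$. So $\hat h$ is holomorphic in the strip
$-\kappa<\re z<k$, and there
$$D_\omega(z)\hat h(z)=\lambda(z)^2(bh+S_\omega)^\wedge(z).$$
This strip contains $I(\omega)$, so $h=K_\omega(bh+S_\omega)$, and hence $h=h_\omega$. The strip also contains the zero
$z_1(\omega)=-z_3(\mu)$ of $D_\omega$. Evaluating at that zero gives $\Theta(\omega)=0$. This holds for all small $\omega<0$, which contradicts
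$\Theta\not\equiv0$.
\end{proof}

\section{Estimates for $N$-soliton states}\label{sec:states}
Let $u$ satisfy \eqref{eq:state}, where the waves are stable and their speeds are distinct and of either sign. Write
$$x_j=n-c_jt-\gamma_j,\qquad u_j=u_{c_j}(x_j),\qquad r_j=r_{c_j}(x_j),\qquad b_j=F'(r_j).$$
Let $\kappa_j$ and $A_j$ be the constants in (P2). Put $v=u-\sum u_j$, and let $\rho$ be its first component. Then
$\dot v=Jv+J\,{}^t(g,0)$, where
\begin{equation}\label{eq:g}
\begin{gathered}
g=F(r)-\sum F(r_j)=f+\Bigl(\sum b_j+Q\Bigr)\rho,\\
f=F\Bigl(\sum r_j\Bigr)-\sum F(r_j),\qquad |Q|\lesssim|\rho|+\sum_{i\ne j}|r_ir_j| .
\end{gathered}
\end{equation}
We often use the elementary formula
\begin{equation}\label{eq:taylor}
F(y+y')-F(y)-F(y')=F'(y)y'+O(|y||y'|^2).
\end{equation}
The first lemma is a version of the monotonicity argument in \cite{Mi1}.

\begin{lemma}\label{lem:mono}
Let $\xi(n)=n$ or $\xi(n)=-|n|$, and let $\sigma>1$. Let $u$ be a solution which is bounded in $l^2$ as $t\to-\infty$ and satisfies
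$\|u(t)\|_{l^2(\xi(n)\ge\sigma t)}\to0$. Then $\|e^{\alpha(\xi(n)-\sigma t)}u(t)\|\lesssim1$ for $t\le t_0$, if $\alpha>0$ is small.
\end{lemma}
\begin{proof}
Take $e^{2\alpha}<\sigma'<\sigma$ and $\psi(y)=e^{2\alpha y}/(1+e^{2\alpha(y-L)})$. Let $\psi_n$ and $\psi_n'$ be the values of $\psi$ and
$\psi'$ at $\xi(n)-\sigma't$. Then $|\psi_n-\psi_{n-1}|\le e^{2\alpha}\min(\psi'_n,\psi'_{n-1})$. The quantity
$\mathcal H=\sum\psi_n(p_n^2/2+V(r_n))$ satisfies
$$\dot{\mathcal H}=\sum(\psi_{n-1}-\psi_n)p_nV'(r_{n-1})-\sigma'\sum\psi'_n\bigl(p_n^2/2+V(r_n)\bigr).$$
Where $\xi(n)\ge\sigma t$ the solution is $o(1)$, so there the second sum dominates the first. At the remaining sites and their
neighbors, $\psi_n+\psi_n'\lesssim e^{2\alpha(\sigma-\sigma')t}$. Hence $\dot{\mathcal H}\le Ce^{2\alpha(\sigma-\sigma')t}$, with $C$ independent of $L$.
Since $\mathcal H\to0$ as $t\to-\infty$, we get $\sum\psi_n|u_n|^2\lesssim e^{2\alpha(\sigma-\sigma')t}$. Let $L\to\infty$.
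\end{proof}

\begin{proposition}\label{prop:exp}
We have $\|v(t)\|\lesssim e^{\eta t}$ as $t\to-\infty$. Consequently $g\in X_{0,\eta}$, $\rho=Gg$ and $\|Q(t)\|_{l^\infty}\lesssim e^{\eta t}$.
\end{proposition}
\begin{proof}
Let $c_1<\dots<c_{N'}$ be the positive speeds, and fix $1<\sigma<\min|c_j|$. Put
$\tilde v=1_{n\le0}u-\sum_{i\le N'}u_i$. Then $\|\tilde v\|\to0$. Lemma \ref{lem:mono} with $\xi=-|n|$ shows that
$\|e^{\alpha(n-\sigma t)}\tilde v\|\lesssim1$ for small $\alpha$. It also shows that $1_{n\le0}u$ solves \eqref{eq:FPU} up to an error of size $O(e^{\eta t})$
supported at $n=0,1$. We prove by induction on $j\le N'$ that
\begin{equation}\label{eq:ind}
\|e^{\alpha_jx_j}\tilde v\|\lesssim e^{\eta t}\quad\text{for some $\alpha_j\in(0,\kappa_1)$}.
\end{equation}

The function $y=u_j+\tilde v$ solves $\dot y=JH'(y)+e$. Here $e$ consists of the cutoff error and of $J$ applied to terms bounded by
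$|r_i||\tilde v|$ with $i\ne j$ and by $|r_ir_l|$ with $i\ne l$. We claim that $\|e^{\alpha x_j}e\|\lesssim e^{\eta t}$ if $\alpha$ is small. For
$|r_i||\tilde v|$ with $i>j$, this holds because the weight is exponentially small at the $i$-th wave. The other terms are exponentially small,
by \eqref{eq:ind} in the case $i<j$, and the weight costs only a factor $e^{C\alpha|t|}$.

Let $\mathcal N(t)=\|e^{\alpha x_j}\tilde v\|$. We know that $\mathcal N(t)\lesssim e^{\alpha(c_j-\sigma)|t|}$. By \eqref{eq:free}, the free flow decays in this
norm at the rate $d=c_j\alpha-\lambda(\alpha)$, and $d>\alpha(c_j-\sigma)$ for small $\alpha$. Moreover $\dot{\tilde v}-J\tilde v$ has weighted norm
$$O\bigl(\|\tilde v\|+\|\tilde v\|\mathcal N+e^{\eta t}\bigr)=o(1)(1+\mathcal N).$$
Apply Duhamel's formula and Gronwall's inequality from a time $s$, and let $s\to-\infty$. We obtain $\mathcal N(t)\to0$.

We now modulate the parameters. Define $t_l$ by $c_jt_l+\gamma_j=l$, and put $y_l=y(t_l,\cdot+l)$. As $l\to-\infty$, we have $y_l\to u_{c_j}$ in
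$l^2\cap l^2_\alpha$. Let $P$ be the spectral projection of $M$ for the eigenvalue $1$. By (P1) and (P3), the map $(c,\gamma)\mapsto Pu_c(\cdot-\gamma)$
is a local diffeomorphism into the range of $P$. Hence
$$y_l=u_{c^l}(\cdot-\gamma^l)+z_l,\qquad Pz_l=0,\qquad (c^l,\gamma^l,z_l)\to(c_j,0,0).$$
On $[t_l,t_{l+1}]$, compare $y$ with the exact wave that has these parameters at time $t_l$. The difference solves a forced linear
equation whose coefficients are within $o(1)$ of those defining $M$. Therefore, in $l^2_\alpha$,
$$y_{l+1}=u_{c^l}\bigl(\cdot-\gamma^l-(c^l-c_j)/c_j\bigr)+Mz_l+o(\|z_l\|_{l^2_\alpha})+O(e^{\eta l}).$$
Applying $P$, we find that both $c^{l+1}-c^l$ and $\gamma^{l+1}-\gamma^l-(c^l-c_j)/c_j$ are $o(\|z_l\|_{l^2_\alpha})+O(e^{\eta l})$. It follows that
$z_{l+1}=Mz_l+o(\|z_l\|_{l^2_\alpha})+O(e^{\eta l})$. Since $M$ has spectral radius less than one on $\ker P$, we get $z_l=O(e^{\eta l})$. Summing
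from $-\infty$ gives $|c^l-c_j|+|\gamma^l|=O(e^{\eta l})$. This proves \eqref{eq:ind}.

After a reflection, the same argument applies to the waves moving to the left. Hence $\sum_j\||u_j||v|\|_{l^1}\lesssim e^{\eta t}$.
Conservation of energy and \eqref{eq:state} give $H(u)=\sum H(u_j)$. Expanding $H(\sum u_j+v)$ in $v$, we obtain
$\frac12\|v\|^2=O(\|v\|^3+e^{\eta t})$. This gives the bound on $v$, and the other claims follow from \eqref{eq:g}.
\end{proof}

We call a pair $(k,\ell)$ \emph{admissible} if $\ell>\lambda(|k|)$ and $\ell+c_jk>0$ for all $j$.

\begin{lemma}\label{lem:many}
Let $(k,\ell)$ be admissible, and let $B=\sum b_j$ or $B=\sum b_j+Q$. If $d\in X_{0,\eta}$ and $(1-BG)d\in X_{k,\ell}$, then
$d\in X_{k,\ell}$. In particular, $f\in X_{k,\ell}$ implies $g,v\in X_{k,\ell}$.
\end{lemma}
\begin{proof}
For $i\ne j$, the norm of $b_iGb_j$ on $X_{k,\ell}$ tends to $0$ as $t_0\to-\infty$. Indeed, long time lags in the integral defining $G$ contribute
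little because $\ell>\lambda(|k|)$. For bounded time lags, we use \eqref{eq:free} with slightly different weights and the fact that
$|x_i-x_j|\to\infty$.

Let $\Pi_j=(1-b_jG)^{-1}$, which exists by Lemma \ref{lem:one} and reflection. Let $\Pi=1+\sum_j(\Pi_j-1)$. Since
$\Pi_j-1=b_jG\Pi_j=\Pi_jb_jG$, we have
$$\Bigl(1-\sum b_iG\Bigr)\Pi=1-\sum_{i\ne j}b_iGb_jG\Pi_j,\qquad
\Pi\Bigl(1-\sum b_iG\Bigr)=1-\sum_{i\ne j}\Pi_jb_jGb_iG.$$
The operator $QG$ is also small. So for very negative $t_0$, the operator $1-BG$ is invertible on both $X_{k,\ell}$ and $X_{0,\eta}$. Its inverse is given by the
same Neumann series in both spaces, and the lemma follows.
\end{proof}

\begin{remark}
The same inverse and the contraction principle solve \eqref{eq:g}, with $\rho=Gg$, in $X_{0,\eta}$. So a solution satisfying
\eqref{eq:state} exists near $t=-\infty$ for all phases, and the theorems are not vacuous. It is global and bounded if $V(r)>0$ for $r\ne0$ and $V(r)\to\infty$ as $|r|\to\infty$.
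\end{remark}

\section{Overtaking collisions}\label{sec:over}
In this section $1<c_1<\dots<c_N$ and $N\ge2$. For $i<j$, let $k_{ij}$ be the real root of
$$c_jk+\lambda(k)=\kappa_i(c_j-c_i).$$
Then $0<k_{ij}<\kappa_i$, and $k_{ij}$ is strictly increasing in $c_j$. Put
$$k_*=\min_{i<j}k_{ij}=\min_jk_{j-1,j},\qquad\lambda_*=\lambda(k_*),\qquad\mu_j=c_jk_*+\lambda_*,\qquad
\mathcal J=\{j:k_{j-1,j}=k_*\}.$$
We have $k_*<\kappa_1$ and $\mu_1<\dots<\mu_N$. Also $\kappa_i(c_j-c_i)\ge\mu_j$, with equality exactly when $i=j-1$ and $j\in\mathcal J$.

For the $j$-th wave, let $K_j$, $T_j$ and $\vartheta_j>0$ denote $K_\mu$, $T(\mu)$ and $\vartheta_{k(\mu)}$ at $\mu=\mu_j$, and let $R_j$ be its reflection
coefficient. Put $a_j=A_{j-1}e^{\kappa_{j-1}(\gamma_j-\gamma_{j-1})}$ for $j\in\mathcal J$, and $a_j=0$ otherwise. Define $C_1=0$ and
\begin{equation}\label{eq:C}
C_j=T_jC_{j-1}+\vartheta_ja_je^{-k_*\gamma_j}R_j(\kappa_{j-1})\qquad(2\le j\le N).
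\end{equation}

\begin{lemma}\label{lem:tail}
For $t\le t_0$, we have $r(t,n)=C_Ne^{k_*n+\lambda_*t}+O(e^{(k_*+\eta)n})$ as $n\to-\infty$. Moreover
$e^{-\beta n}u(t)\in l^2$ for $0\le\beta<k_*$.
\end{lemma}
\begin{proof}
Call a function \emph{negligible} if it lies in $X_{k,\ell}$ for all $(k,\ell)$ near $(k_*,\lambda_*)$. A function bounded by
$e^{\mu t+k_*x_j-\eta|x_j|}$ with $\mu>\mu_j$ is negligible.

We have $|f|\lesssim\sum_{i<j}|r_j|e^{\kappa_ix_i}$ and $x_i=x_j+(c_j-c_i)t+\gamma_j-\gamma_i$. So $f\in X_{k,\lambda_*}$ for $0\le k<k_*$. By Lemma
\ref{lem:many}, $v\in X_{k,\lambda_*}$ for the same $k$, which proves the last claim. It follows that $\rho^2\in X_{k,2\lambda_*}$ for
$0\le k<2k_*$, so $\rho^2$ is negligible. The products $r_ir_j\rho$ with $i\ne j$ are negligible too, because $|r_ir_j|\lesssim e^{\eta t-\eta|x_j|}$.
Hence $Q\rho$ is negligible.

Apply \eqref{eq:taylor} with $y=r_j$ and $y'=\sum_{i<j}r_i$, and sum over $j$. By (P2),
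$$f=\sum_{i<j}\Bigl(A_ib_je^{\kappa_ix_i}+O\bigl(|r_j|e^{(\kappa_i+\eta)x_i}\bigr)\Bigr).$$
Therefore
\begin{equation}\label{eq:main}
\Bigl(1-\sum b_jG\Bigr)g=\sum_{j\in\mathcal J}a_je^{\mu_jt}b_je^{\kappa_{j-1}x_j}+\text{negligible terms}.
\end{equation}

Put $\phi_1=0$. For $j\ge2$, use Lemma \ref{lem:fred} to define a bounded function $\phi_j(x)$ by
$$\phi_j-b_jK_j\phi_j=b_j\bigl(C_{j-1}e^{k_*\gamma_j}e^{k_*x}+a_je^{\kappa_{j-1}x}\bigr),$$
where $b_j$ is regarded as a function of $x$. Then $\phi_j$ decays exponentially at $+\infty$ and is $O(e^{\kappa_jx})$ at $-\infty$. By \eqref{eq:recip},
\eqref{eq:TR} and \eqref{eq:C}, we have $\vartheta_je^{-k_*\gamma_j}\hat\phi_j(k_*)=C_j-C_{j-1}$. So \eqref{eq:shift} gives
\begin{equation}\label{eq:emit}
G\bigl(e^{\mu_it}\phi_i(x_i)\bigr)=(C_i-C_{i-1})e^{k_*n+\lambda_*t}+O\bigl(e^{\mu_it+(k_*+\eta)x_i}\bigr)\qquad(i\ge2).
\end{equation}
The left side is also $O(e^{\mu_it})$.

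If $i>j$, then $b_j$ times the left side of \eqref{eq:emit} is negligible, because $\mu_i>\mu_j$. If $i<j$, then $b_j$ times the error term is
negligible, because $\mu_i+(k_*+\eta)(c_j-c_i)>\mu_j$. Hence $\sum_je^{\mu_jt}\phi_j(x_j)$ also satisfies \eqref{eq:main}. By Lemma
\ref{lem:many}, it differs from $g$ by an element of $X_{k,\ell}$ for some $k>k_*$ and $\ell>\lambda(k)$. Apply $G$ and sum \eqref{eq:emit} over $i$.
Since $r_j=O(e^{\kappa_1n})$ for fixed $t$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:crit}
If $u$ is bounded in $l^2$ on $\R$ and $C_N\ne0$, then \eqref{eq:loss} holds.
\end{proposition}
\begin{proof}
Suppose that $\|u(t)\|_{l^2(n\le\sigma t)}\to0$ as $t\to+\infty$ for some $\sigma>1$. Lemma \ref{lem:mono} and the symmetry $(t,n)\to(-t,-n)$ give
\begin{equation}\label{eq:left}
\|e^{-\alpha(n-\sigma t)}u(t)\|\lesssim1\quad\text{for large $t$}.
\end{equation}
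Let $0<\beta<k_*$. Since $\sup_{n\le0}|r|\to0$, we have $\|e^{-\beta n}F(r)\|\le o(1)\|e^{-\beta n}r\|+C$. By \eqref{eq:free} and Gronwall's inequality,
$\|e^{-\beta n}u(t)\|\lesssim e^{(\lambda(\beta)+\delta)t}$ for $t\ge0$ and every $\delta>0$. Since $F(r)=O(r^2)$ and $2\lambda(k/2)<\lambda(k)$ for $k>0$, the function
$$Z(t,k)=-\lambda(k)^2\int_t^\infty e^{-\lambda(k)s}\sum_ne^{-kn}F(r(s,n))\,ds$$
is holomorphic in $k$ near the interval $(0,2k_*)$.

For $0<k<k_*$, put $Y(t,k)=\sum_ne^{-kn}r(t,n)$. The equation for $r$ gives
$\pd_t\bigl(e^{-\lambda t}(\dot Y+\lambda Y)\bigr)=\pd_tZ$, where $\lambda=\lambda(k)$. For small $k$, \eqref{eq:left} shows that $Y$ and $\dot Y$ are bounded as
$t\to+\infty$. Hence $e^{-\lambda t}(\dot Y+\lambda Y)=Z$ for small $k$. By analyticity, this holds for all $k\in(0,k_*)$. So for $t_1<t_2\le t_0$,
$$e^{\lambda t_2}Y(t_2,k)-e^{\lambda t_1}Y(t_1,k)=\int_{t_1}^{t_2}e^{2\lambda t}Z(t,k)\,dt,$$
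and the right side stays bounded as $k\uparrow k_*$. By Lemma \ref{lem:tail}, the left side equals
$$\frac{C_N(e^{2\lambda_*t_2}-e^{2\lambda_*t_1})}{k_*-k}+O(1).$$
Hence $C_N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}\,{\rm(i)}]
For $N=2$, the constant $C_2$ is a nonzero multiple of $R(\kappa(c'))$, where $R$ is the reflection coefficient of $u_c$. By Lemma \ref{lem:mero} and
Proposition \ref{prop:R}, $R$ has finitely many zeros in $(0,\kappa(c))$. Put the corresponding speeds $c'$ into $\mathcal E$, and apply Proposition \ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
If $\mathcal J=\{j\}$, then $C_N$ is a nonzero multiple of $R_j(\kappa_{j-1})\prod_{l>j}T_l$. So $C_N\ne0$ for all phases, unless one of the following
holds for some indices $2\le j<l$ (only $j$ is needed in (b)):
\begin{itemize}
\item[(a)] $k_{j-1,j}=k_{l-1,l}$;
\item[(b)] $R_j(\kappa_{j-1})=0$;
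\item[(c)] the transmission coefficient of $u_{c_l}$ vanishes at $c_lk_{j-1,j}+\lambda(k_{j-1,j})$.
\end{itemize}
These conditions define relatively closed sets, because $K_\mu$ and $b$, and with them $R$ and $T$, depend continuously on the speed.
Fix all speeds but one. Condition (a) holds for at most one $c_l$. Condition (b) holds for finitely many $c_{j-1}$. Condition (c) holds for a discrete set of $c_{j-1}$, by
Lemma \ref{lem:mero}(ii) and because $k_{j-1,j}$ is a nonconstant analytic function of $c_{j-1}$. By Fubini's theorem, the exceptional set is null.
\end{proof}

\section{Head-on collisions}\label{sec:head}
In a head-on collision, the obstruction is the value of the same function $R$ at a point which is in general complex. We begin by locating this point.

\begin{lemma}\label{lem:arc}
Let $c\ge\sinh1$ and $\kappa=\kappa(c)$. There is a continuous curve $s(\mu)$, $0\le\mu\le2c\kappa$, with $s(0)=0$ and $\nu(s(\mu))=\mu$. It is real for small $\mu$, and
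\begin{equation}\label{eq:window}
k(\mu)<\re s(\mu)<\kappa+\frac\mu{2c}\le\kappa+k(\mu)\qquad(0<\mu\le2c\kappa).
\end{equation}
The function $R$ has finitely many zeros on this curve.
\end{lemma}
\begin{proof}
For $\mu\le\nu_0$, take $s(\mu)\in[0,s_0]$. Then continue along the arc
$$s=\xi+2iy,\qquad\cosh\frac\xi2=\frac{cy}{\sin y},\qquad\xi>0,\quad0<y<\pi .$$
On this arc, $\nu(s)=c\xi-2\sinh\frac\xi2\cos y$ is real and $\nu'(s)\ne0$. So $\nu$ increases along it from $\nu_0$ to $\infty$.

The first inequality in \eqref{eq:window} holds because $s(\mu)\ne k(\mu)$ is a zero of $D_\mu$ with positive real part. The last one holds because
$\lambda(k)\le ck$ for $0\le k\le\kappa$. The middle one is obvious on $[0,s_0]$. On the arc, it says that
$$\xi+\frac2c\sinh\frac\xi2\cos y<2\kappa .$$
If $y>\pi/2$, the left side is less than $\xi$, and $\xi<\mu/c\le2\kappa$. If $y\le\pi/2$, it is less than
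$$2\log(2c)+2\Bigl(\log\frac y{\sin y}+y\cot y\Bigr)\le2\log(2c)+2,$$
since the expression in parentheses is decreasing. The assumption $c\ge\sinh1$ means $\kappa\ge2$. So $2c<e^{\kappa/2}$, and
$2\log(2c)+2<\kappa+2\le2\kappa$.

By \eqref{eq:window} and Lemma \ref{lem:mero}, $R$ is meromorphic on a connected neighborhood of the union of $[0,\kappa]$ and the curve. The last claim follows from
Proposition \ref{prop:R}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}\,{\rm(ii)}]
Let $\kappa'=\kappa(c')<\kappa$, $\bar c=c+c'$ and $\mu=\bar c\kappa'$. Then $k(\mu)=\kappa'$. Moreover $\mu$ increases from $0$ to $2c\kappa$ as $c'$ runs through $(1,c)$.
By Lemma \ref{lem:arc}, it suffices to show that an elastic collision forces $R(s(\mu))=0$.

Let $u_1$ and $u_2$ be the incoming waves, with speeds $c$ and $-c'$. Write $x=x_1$, so that $x_2=x+\bar ct+{\rm const}$. Let $u_2^+$ be the outgoing wave with speed $-c'$, extended to all times, and let $r_2^+$ be its first component. Put
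$$W=u-u_1-u_2^+,\qquad S=F(r)-F(r_1)-F(r_2^+),\qquad y=r-r_1=r_2+\rho .$$
Then $\dot W=JW+J\,{}^t(S,0)$. The first component of $W$ is $y-r_2^+$. By \eqref{eq:taylor},
\begin{equation}\label{eq:Sdec}
S=b_1y+O(|r_1|y^2)+O\bigl((|y|+|r_2^+|)|W|\bigr).
\end{equation}
We study
$$\Psi(z)=\int_\R e^{-\nu(z)t}\sum_ne^{-zx}S(t,n)\,dt .$$

\emph{Step 1: estimates for $t\ge0$.} Let $0<K<\kappa$. For small $\eta$, the pair $(-K,cK+\eta)$ is admissible and $f\in X_{-K,cK+\eta}$. By Lemma \ref{lem:many}, any
$2$-soliton state formed by these two waves satisfies $\|e^{Kx_1}v\|\lesssim1$ for $t\le0$. Apply this to the solution obtained from $u$ by $(t,n)\to(-t,-n)$. We get
\begin{equation}\label{eq:plus}
\|e^{-Kx}W(t)\|\lesssim1\qquad(t\ge0,\ 0\le K<\kappa).
\end{equation}
We have $|S|\lesssim(|r_2^+|+|r_1|+|W|)(|r_1|+|W|)$. So for $\kappa'<K<\kappa$ and $0<\theta<K+\kappa'$, the Cauchy--Schwarz inequality gives
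\begin{equation}\label{eq:Splus}
\sum_ne^{-\theta x}|S|\lesssim e^{\bar c\max(\theta-K,0)t}\qquad(t\ge0).
\end{equation}

\emph{Step 2: estimates for $t\le0$.} For $0<k<\kappa'$, the pair $(k,\lambda(\kappa'))$ is admissible. Since $|f|\lesssim|r_1|e^{\kappa'x_2}$, we have
$f\in X_{k,\lambda(\kappa')}$. So $v\in X_{k,\lambda(\kappa')}$ by Lemma \ref{lem:many}. Since $\lambda(\kappa')>c'k$, it follows that
\begin{equation}\label{eq:minus}
\|e^{-kx}y\|+\|e^{-kx}r_2^+\|+\|e^{-kx}W\|\lesssim e^{\bar ckt}\qquad(t\le0,\ 0<k<\kappa').
\end{equation}
We also claim that
\begin{equation}\label{eq:back}
\|e^{-Kx}W(t)\|\lesssim e^{\eta t}\qquad(t\le0),
\end{equation}
where $\eta$ is locally uniform in $K\in(0,\kappa)$. This norm is finite at $t=0$ by \eqref{eq:plus}. By \eqref{eq:free}, the free flow decays in it backward in time, at the rate
$\nu(K)>0$. In \eqref{eq:Sdec}, the terms containing $r_1$ or $b_1$ have weighted norm $O(e^{\eta t})$ by \eqref{eq:minus}. In the last term, $|y|+|r_2^+|=o(1)$ where
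$x\le\bar c|t|/2$, and elsewhere the weight is exponentially small. So $\|e^{-Kx}S\|\le o(1)\|e^{-Kx}W\|+Ce^{\eta t}$, and Gronwall's inequality gives \eqref{eq:back}.

Let $0<\theta<\kappa+\kappa'$, and let $k<\min(\theta,\kappa')$ be close to that minimum. By \eqref{eq:Sdec}, \eqref{eq:minus} and \eqref{eq:back} with $K=\theta-k$,
\begin{equation}\label{eq:Sminus}
\sum_ne^{-\theta x}|S|\lesssim e^{\bar ckt}\qquad(t\le0).
\end{equation}

\emph{Step 3: $\Psi$ vanishes on the curve.} By \eqref{eq:Splus} and \eqref{eq:Sminus}, $\Psi$ is holomorphic on the open set where $0<\re z<\kappa+\kappa'$ and
$$\bar c\max(\re z-\kappa,0)<\re\nu(z)<\bar c\min(\re z,\kappa').$$
This set contains $s(\mu')$ for $0<\mu'<\mu$. Indeed, this follows from \eqref{eq:window}, from $\bar c<2c$, and from
$\mu'=ck(\mu')+\lambda(k(\mu'))\le\bar ck(\mu')$.

For small real $z>0$, put $Y=\sum_ne^{-zn}(y-r_2^+)$ and $\lambda=\lambda(z)$. The equation for $W$ shows that the integrand of $\Psi(z)$ is a constant multiple of
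$\pd_t\bigl(e^{\lambda t}(\dot Y-\lambda Y)\bigr)$. Moreover
$$|e^{\lambda t}(\dot Y-\lambda Y)|\lesssim e^{-\nu(z)t}\sum_ne^{-zx}|W| .$$
The right side tends to $0$ as $t\to+\infty$ by \eqref{eq:plus}. It tends to $0$ as $t\to-\infty$ by \eqref{eq:minus}, because $\nu(z)<\bar cz$. Hence $\Psi(z)=0$. By analytic continuation,
\begin{equation}\label{eq:zero}
\Psi(s(\mu'))=0\qquad(0<\mu'<\mu).
\end{equation}

\emph{Step 4: the pole at $s(\mu)$.} Define $A_*\ne0$ by $A_2e^{\kappa'x_2}=A_*e^{\mu t+\kappa'x}$. Let $g_0=A_*e^{\mu t}\varphi_\mu(x)$, with $\varphi_\mu$ as in \eqref{eq:w}.
Then $g_0\in X_{0,\eta}$ because $\kappa'<\kappa$, and $g_0-b_1Gg_0=A_*e^{\mu t}b_1e^{\kappa'x}$. By \eqref{eq:g}, \eqref{eq:taylor} and (P2),
$$(1-b_1G-b_2G)(g-g_0)=O\bigl(|r_1|e^{(\kappa'+\eta)x_2}\bigr)+Q\rho+A_*e^{\mu t}b_2\,(K_\mu\varphi_\mu)(x).$$
Recall that $K_\mu\varphi_\mu$ is bounded, $\|Q\|_{l^\infty}\lesssim e^{\eta t}$ and $\rho\in X_{k,\lambda(\kappa')}$. So there is an $\ell>\lambda(\kappa')$ such that the right side
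lies in $X_{k,\ell}$ for all $k<\kappa'$ close to $\kappa'$. Choose $k$ so close to $\kappa'$ that $\ell+ck>\mu$. By Lemma \ref{lem:many},
$$\bigl\|e^{-kx}\bigl(\rho-A_*e^{\mu t}K_\mu\varphi_\mu\bigr)\bigr\|\lesssim e^{(\mu+\eta)t}.$$
Also $r_2=A_*e^{\mu t+\kappa'x}+O(e^{(\kappa'+\eta)x_2})$.

Let $\theta$ be near $\re s(\mu)$, which lies in $(\kappa',\kappa+\kappa')$. The last two estimates give
$\sum_ne^{-\theta x}|b_1y-g_0|\lesssim e^{(\mu+\eta)t}$. The two error terms in \eqref{eq:Sdec} obey the same bound. For the first, use \eqref{eq:minus} twice, with one
exponent close to $\kappa'$ and one small fixed exponent. For the second, use \eqref{eq:minus} with $k$ close to $\kappa'$, and \eqref{eq:back} with $K=\theta-k$. Hence
$$\sum_ne^{-\theta x}\bigl|S-A_*e^{\mu t}\varphi_\mu(x)\bigr|\lesssim e^{(\mu+\eta)t}\qquad(t\le0).$$
The sum $\sum_ne^{-zx}\varphi_\mu(x)$ is periodic in $t$, with mean $\hat\varphi_\mu(z)$. The part of $\Psi$ coming from $t\ge0$ is holomorphic at $s(\mu)$, by \eqref{eq:Splus}
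and \eqref{eq:window}. Therefore
$$\Psi(s(\mu'))=\frac{A_*\hat\varphi_\mu(s(\mu'))}{\mu-\mu'}+O(1)\qquad\text{as }\mu'\uparrow\mu .$$
By \eqref{eq:zero}, we conclude that $R(s(\mu))=\hat\varphi_\mu(s(\mu))=0$. This completes the proof of Theorem \ref{thm:1}.
\end{proof}

\appendix
\section{Stable solitary waves}\label{sec:app}
Here we relate (P1)--(P3) to the literature.

An exponentially decaying profile solves $r_c=K_0F(r_c)$. Since $F(r)=O(r^2)$, we can move the contour repeatedly until it passes the poles $\pm\kappa$. For even
$r_c$, this gives the expansion in (P2) with
$$A=\frac{c\kappa}{2(\cosh\frac\kappa2-c)}\int_\R e^{\kappa x}F(r_c(x))\,dx .$$
So (P2) holds whenever $F(r_c)\not\equiv0$ does not change sign. The profile $p_c(x)=-c^{-1}\int_{x-1}^xV'(r_c)$ decays at the same rate as $r_c$.

\begin{claim}\label{cl:weight}
If {\rm(P3)} holds for one $\alpha\in(0,\kappa)$, then it holds for all of them.
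\end{claim}
\begin{proof}
Since $b$ decays, $M$ is a compact perturbation of $e^\pd e^{J/c}$. By \eqref{eq:free}, the latter has spectral radius less than one on $l^2_\alpha$. So the spectrum
of $M$ outside the open unit disc consists of finitely many eigenvalues of finite multiplicity.

A generalized eigenvector for such an eigenvalue gives a solution $v$ of the linearized equation for which $\|e^{\alpha x}v\|$ grows at most polynomially as $t\to-\infty$. Hence
$v(t)=\int_{-\infty}^te^{(t-s)J}J\,{}^t(bv_1(s),0)\,ds$. For any $\alpha'\in(0,\kappa)$, the norm $\|e^{\alpha'x}bv_1\|$ also grows at most polynomially. So $v(t)\in l^2_{\alpha'}$ by
\eqref{eq:free}. Thus these generalized eigenspaces do not depend on $\alpha$.
\end{proof}

The linear stability condition of Friesecke and Pego \cite{FP2} requires, for some $\alpha\in(0,\kappa)$ and $\beta>0$, that
$$\|e^{\alpha(n-ct)}\mathcal U(t,s)v\|\lesssim e^{-\beta(t-s)}\|e^{\alpha(n-cs)}v\|\qquad(t\ge s)$$
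whenever $v$ is symplectically orthogonal to $\pd_xu_c$ and $\pd_cu_c$ at time $s$. If $dH(u_c)/dc\ne0$, such $v$ form an invariant complement to the span of these two
modes, and (P3) follows. These two conditions and (P1) are known in the following cases.
\begin{itemize}
\item Small waves, when $V'''(0)\ne0$ \cite{FP1,FP2,FP3,FP4}.
\item All solitons of the Toda lattice \cite{MP}.
\item Waves of sufficiently large speed for the Lennard-Jones potential. This is \cite{HM}, combined with the spectral criterion of \cite{FP3}.
\end{itemize}
In each case $F(r_c)$ has one sign, so (P2) holds too. The next claim gives examples of moderate size.

\begin{claim}
Let $V(r)=e^r-1-r+\delta V_1(r)$, where $V_1$ is smooth and $V_1(r)=O(r^4)$. Let $\mathcal I\subset(1,\infty)$ be a compact interval. For small $|\delta|$, the Toda solitons with speeds in
$\mathcal I$ continue to a curve of stable waves of $V$.
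\end{claim}
\begin{proof}
Let $\delta=0$, and let $w$ be an exponentially decaying solution of $w=K_0(bw)$. Then $w$ is the first component of a traveling solution of the linearized equation, which gives a fixed vector of $M$.
Since $M\pd_cu_c=\pd_cu_c-c^{-1}\pd_xu_c$, (P3) shows that this vector is a multiple of $\pd_xu_c$. Hence $w$ is a multiple of the odd function $r_c'$.

So $1-K_0b$ is invertible on even functions with a small exponential weight. The implicit function theorem, applied to $r=K_0F(r)$, gives (P1) for small $|\delta|$. The constant $A$ depends continuously
on $(c,\delta)$, and so does the operator $M$ in norm. This gives (P2). It also shows that the spectrum of $M$ stays in the open unit disc, except for eigenvalues near $1$ of total multiplicity
two. The vectors $\pd_xu_c$ and $\pd_cu_c$ account for these, so (P3) holds.
\end{proof}

\end{document}
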